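\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{tikz}

\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\sim_R}
\newcommand{\nto}{\nrightarrow}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{quest}{Question}

\begin{document}

\title{Undecidability of Ramsey equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that no algorithm can decide whether two given finite graphs are Ramsey equivalent. From any Turing machine we construct two graphs which have the same Ramsey graphs if and only if the machine runs forever. If the machine halts then infinitely many Ramsey-minimal graphs separate the pair, so Szab\'o's weaker relation of Ramsey closeness is undecidable as well.
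\end{abstract}
\maketitle

We write $G\to H$, and call $G$ Ramsey for $H$, if every red-blue colouring of the edges of $G$ contains a monochromatic copy of $H$. Two graphs $H$ and $H'$ are Ramsey equivalent, in symbols $H\re H'$, if exactly the same graphs are Ramsey for both.

This relation was defined by Szab\'o, Zumstein, and Z\"urcher \cite{SZZ}, who found that a clique can be equivalent to the disjoint union of itself and some smaller cliques. Bloom and Liebenau \cite{BL} proved their conjecture that $K_n\re K_n+K_{n-1}$ for $n\geq4$. Fox, Grinshpun, Liebenau, Person, and Szab\'o \cite{FGLPS} bounded the number of smaller cliques that can be added, and showed that no connected graph other than $K_n$ is equivalent to $K_n$.

Much subsequent work has looked for ways of telling when two graphs are equivalent. Equivalent graphs have the same clique number, by a theorem of Ne\v{s}et\v{r}il and R\"odl \cite{NR}, and the same chromatic number, as Savery \cite{Sa} showed following Axenovich, Rollin, and Ueckerdt \cite{ARU}. Clemens, Liebenau, and Reding \cite{CLR} proved that equivalent $3$-connected graphs are isomorphic. For colourings of vertices the problem is completely solved: Axenovich and Schmitteckert \cite{AS} recently showed that the analogous relation is just isomorphism.

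One would like a criterion for edge colourings which applies to all pairs of graphs. It could not be entirely explicit, since the known examples already involve Ramsey numbers, but it might still reduce each instance to a finite computation. We show that there is no such criterion.

\begin{theorem}\label{main}
Ramsey equivalence is undecidable. More precisely, from any Turing machine $M$ one can compute a connected graph $H$ and a graph $H'$, obtained from $H$ by adding further components, each with at least one edge, such that
\[H\re H'\quad\text{if and only if}\quad M\text{ does not halt}.\]
\end{theorem}

A non-equivalence can always be certified by exhibiting a graph which is Ramsey for just one of the pair. Ramsey equivalence is therefore $\Pi^0_1$-complete, and we also obtain the following.

\begin{corollary}\label{cor}
The order of the smallest graph which is Ramsey for exactly one of two non-equivalent graphs is not bounded by any computable function of their orders. If ZFC is consistent, then there are two Ramsey equivalent graphs whose equivalence cannot be proved in ZFC.
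\end{corollary}

The proof passes through a problem about vertex partitions. A \emph{splitting} of a graph $R$ is an independent set $J$ such that $R-J$ has maximum degree at most one, and $R$ is \emph{splittable} if it has a splitting. We first show that one cannot decide whether every graph avoiding a given finite family $\cF$ of subgraphs is splittable. We then form $H'$ by adding many copies of each member of $\cF$ to a suitable graph $H$. Suppose that a colouring contains a red $H$ but no monochromatic $H'$. In the critical case, the red graph avoids all of $\cF$ outside a set of bounded size. The graph $H$ is designed so that a splitting of what remains is exactly what is needed to recolour without a monochromatic $H$.

Szab\'o proposed a weakening of Ramsey equivalence (see \cite{BL}). A graph is Ramsey-minimal for $H$ if it is Ramsey for $H$ and none of its proper subgraphs is. Let $\cD(H,H')$ be the set of graphs which are Ramsey-minimal for one of $H,H'$ and are not Ramsey for the other. The two graphs are \emph{Ramsey close} if $\cD(H,H')$ is finite. Equivalent graphs are close, and for our pairs the converse holds.

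\begin{theorem}\label{close}
If $M$ halts then, for the graphs $H$ and $H'$ of Theorem~\ref{main}, the set $\cD(H,H')$ is infinite. In particular, Ramsey closeness is undecidable.
\end{theorem}

Several ingredients come from earlier work. Proving equivalence by recolouring around a bounded set is the method of \cite{SZZ,BL}, and the graph witnessing non-equivalence is adapted from the construction for disjoint cliques in \cite{FGLPS}. Our choice of $H$ exploits the gap between Tur\'an-type and random colourings for off-diagonal Ramsey numbers of books, which was studied by Conlon, Fox, and Wigderson \cite{CFW}. Wang tiles have been used to prove the undecidability of other problems about local conditions on graphs, for example in \cite{Cs,CT}, and we combine them with the parity constraints of Tseitin \cite{Ts}.

\medskip
\noindent
{\bf Notation.} Graphs are finite and simple, $\abs{G}$ is the number of vertices of $G$, and subgraphs need not be induced. A graph is $\cF$-free if it has no subgraph isomorphic to a member of $\cF$. We write $G_1+G_2$ for the disjoint union, $sG$ for $s$ disjoint copies of $G$, and $G_1\vee G_2$ for the graph obtained from $G_1+G_2$ by adding all edges between $G_1$ and $G_2$. Unless we say otherwise, a colouring is a red-blue colouring of edges. The Ramsey number $r(G_1,G_2)$ is the least $n$ such that every colouring of $K_n$ has a red $G_1$ or a blue $G_2$.

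\medskip
\noindent
{\bf Structure of the paper.} Section~\ref{sec-split} deals with splittings and involves no Ramsey theory. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{sec-proof}, and Theorem~\ref{close} in Section~\ref{sec-close}. We end with some open questions.

\section{Splittings and tilings}\label{sec-split}

A Wang tile is a unit square with a symbol on each side. Given a finite nonempty set $\cT$ of tiles, a tiling places a member of $\cT$, without rotation, at each position of $\Z^2$, so that abutting sides carry the same symbol. Tilings of a finite square or of a torus $\Z_a^2$ are defined in the same way. A tiling of $\Z^2$ is periodic if it is invariant under translation by $(a,0)$ and $(0,a)$ for some $a\geq1$. We use the theorem of Gurevich and Koryakov \cite{GK} in the following form: \emph{from any Turing machine one can compute a set of tiles which has a periodic tiling if and only if the machine halts.}

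The aim of this section is the following lemma.

\begin{lemma}\label{lem-family}
From a set of tiles $\cT$ one can compute a finite family $\cF$ of connected graphs, each with at least one edge, such that $K_{1,5}\in\cF$ and the following hold.
\begin{enumerate}
\item If $\cT$ has no periodic tiling, then every $\cF$-free graph is splittable.
\item If $\cT$ has a periodic tiling, then for every $\ell$ there is an $\cF$-free graph which is not splittable, but whose subgraphs on at most $\ell$ vertices are all splittable.
\end{enumerate}
\end{lemma}

Subgraphs and disjoint unions of splittable graphs are splittable. A splitting $J$ contains exactly one vertex of each triangle, and the other two vertices of the triangle have all their remaining neighbours in $J$. Consequently:
\begin{itemize}
\item[$(*)$] if $uv$ is an edge and $u$ lies in a triangle not containing $v$, then every splitting contains exactly one of $u$ and $v$.
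\end{itemize}
Conversely, splittings of disjoint graphs combine to give a splitting after we add edges between these graphs, provided that each new edge has exactly one end in the combined set.

A \emph{junction} consists of three disjoint triangles $x_ia_ib_i$ and three further vertices $c_i$, where $i\in\Z_3$ and $c_i$ is joined to $b_i$ and $a_{i+1}$. The vertices $x_1,x_2,x_3$ are its \emph{ports}. For $k\geq2$, we form a graph $Z_k$ from two disjoint junctions by joining a port $v_0$ of the first to a port $v_k$ of the second by a new path $v_0v_1\cdots v_k$, called the \emph{wire}. For each even $i$ with $0<i<k$ we also add two new vertices forming a triangle with $v_i$ (see Figure~\ref{fig}). The four unused ports are the \emph{terminals} of $Z_k$, which we name north, east, south, and west in some fixed way.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[v/.style={circle,fill,inner sep=1.3pt}]
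\foreach \s/\cx/\ang in {L/0/0,R/7/180}{
 \begin{scope}[xshift=\cx cm,rotate=\ang]
 \foreach \j/\th in {1/0,2/120,3/240}{
  \node[v] (\s x\j) at (\th:1.7) {};
  \node[v] (\s a\j) at (\th-20:1) {};
  \node[v] (\s b\j) at (\th+20:1) {};
  \node[v] (\s c\j) at (\th+60:1) {};
  \draw (\s a\j)--(\s x\j)--(\s b\j)--(\s a\j) (\s b\j)--(\s c\j);
 }
 \draw (\s c1)--(\s a2) (\s c2)--(\s a3) (\s c3)--(\s a1);
 \end{scope}}
\foreach \j/\th in {1/0,2/120,3/240}{
 \node at (\th-20:0.7) {\scriptsize $a_{\j}$};
 \node at (\th+20:0.7) {\scriptsize $b_{\j}$};
 \node at (\th+60:0.7) {\scriptsize $c_{\j}$};}
\node at (120:2) {\scriptsize $x_2$};
\node at (240:2) {\scriptsize $x_3$};
\draw (Lx1)--(Rx1);
\foreach \px in {2.6,3.5,4.4}{\node[v] at (\px,0) {};}
\node[v] at (3.15,0.7) {}; \node[v] at (3.85,0.7) {};
\draw (3.5,0)--(3.15,0.7)--(3.85,0.7)--cycle;
\foreach \j/\px in {0/1.7,1/2.6,2/3.5,3/4.4,4/5.3}{\node at (\px,-0.3) {\scriptsize $v_{\j}$};}
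\end{tikzpicture}
\caption{The graph $Z_4$. Here $v_0=x_1$.}
\label{fig}
\end{figure}

\begin{lemma}\label{lem-gadget}
A set $P$ of terminals of $Z_k$ is the set of terminals in some splitting if and only if $\abs{P}\equiv k\pmod 2$. For every edge $e$ of $Z_k$, the graph $Z_k-e$ has a splitting with an even number of terminals and one with an odd number.
\end{lemma}
\begin{proof}
Let $J$ be a splitting of a junction. By $(*)$, we have $b_i\in J$ if and only if $a_{i+1}\in J$. As $J$ has one vertex in each of the three triangles, it contains an odd number of ports. The splittings $\{x_1,x_2,x_3,c_1,c_2,c_3\}$ and $\{x_1,b_2,a_3,c_1,c_3\}$ show, by symmetry, that every odd set of ports occurs.

By $(*)$ again, a splitting of $Z_k$ contains alternate vertices of the wire, so the number of $v_0,v_k$ that it contains is congruent to $k$ modulo $2$. The same is then true of the number of terminals. Conversely, let $\abs{P}\equiv k$. Include or exclude $v_0$ and $v_k$ so that each junction has an odd number of chosen ports. These choices are consistent with alternation along the wire, and they extend to the junctions and to the triangles on the wire.

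For the last assertion we need a splitting of $Z_k-e$ with the other parity. If $e$ lies in a junction then, up to the symmetries of the junction, it is one of $a_1b_1$, $x_1b_1$, and $b_1c_1$. In these three cases,
\[\{a_1,b_1,a_2,b_3,c_2\},\qquad \{x_1,b_1,a_2,x_3,c_2,c_3\},\qquad \{x_1,a_2,x_3,c_2,c_3\}\]
respectively are splittings of the junction minus $e$ with an even number of ports. We extend to the rest of $Z_k$ as before. If $e$ lies on the wire, we alternate along every edge of the wire except $e$, and extend as before. Finally, suppose that $e$ lies in the triangle attached at $v_i$. We exclude both $v_{i-1}$ and $v_i$, and alternate along all other edges of the wire. Of the two other vertices of that triangle, we include those still adjacent to $v_i$. Since $v_{i-1}$ has degree two, the edge $v_{i-1}v_i$ is a component of the complement of the chosen set, and we again extend as before.
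\end{proof}

We now assemble these graphs into grids. Enumerate the set $\cT\times\Z_3^2$ as $\lambda_1,\dots,\lambda_d$, and give both $Z_{2j}$ and $Z_{2j+1}$ the \emph{label} $\lambda_j$. From now on we only consider $2\leq k\leq 2d+1$. The graphs $Z_k$ have distinct orders, so the label is determined by the isomorphism type. We refer to the two parts of a label as its \emph{tile} and its \emph{coordinate}.

A \emph{pattern} on a square or a torus places a copy of some $Z_{k(u)}$, called a \emph{cell}, at each position $u$. We require that the tiles form a tiling, and that the coordinate increases by $(1,0)$ with each step east and by $(0,1)$ with each step north. We regard a pattern as a graph, by joining the east terminal of each cell to the west terminal of its eastern neighbour, and the north terminal to the south terminal of its northern neighbour, whenever these neighbours exist. The new edges are called \emph{bonds}. A pattern has maximum degree at most $4$.

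\begin{lemma}\label{lem-parity}
Take a connected graph formed by a set $B$ of cells and $b$ of the bonds between them, and call a terminal loose if it lies on none of these bonds. A set $P$ of loose terminals is the set of loose terminals in some splitting if and only if
\[\abs{P}+b\equiv\sum_{u\in B}k(u)\pmod 2.\]
\end{lemma}
\begin{proof}
By $(*)$ a splitting contains one end of each bond, so necessity follows by summing the conditions of Lemma~\ref{lem-gadget}. For sufficiency, take a rooted spanning tree on the cells, and choose one end of each bond outside the tree arbitrarily. Working from the leaves towards the root, choose one end of the bond from each cell $u$ to its parent so that the number of chosen terminals of $u$, including those in $P$, is congruent to $k(u)$. The congruence in the statement gives the same property for the root. Now apply Lemma~\ref{lem-gadget} to each cell.
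\end{proof}

\begin{lemma}\label{lem-rigid}
In a pattern on a square, every subgraph isomorphic to some $Z_k$ is a cell.
\end{lemma}
\begin{proof}
Two terminals of a cell are at distance at least $4$ in that cell. A cycle which uses a bond uses at least four, and so has length at least $20$. It follows that the only triangles are those in the construction, which are pairwise disjoint, and that the only $9$-cycles are the cycles $a_1b_1c_1a_2b_2c_2a_3b_3c_3$ of the junctions. Hence an embedding of $Z_k$ maps junctions onto junctions and ports to ports.

Each edge of the wire of $Z_k$ has an end in a triangle not containing that edge, so its image lies in no triangle. The edges of the pattern which lie in no triangle form vertex-disjoint paths, namely the paths $b_ic_ia_{i+1}$, the wires, and the bonds. The image of the wire joins two ports and has length $k\geq2$, so it is the whole wire of a cell. The image of $Z_k$ is then that cell.
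\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-family}]
Let $g=\abs{Z_{2d+1}}$ be the largest order of a cell, and put $\rho=25g$ and $f=5^\rho$. Let $\cF$ consist of the connected graphs with between $2$ and $f$ vertices which are not subgraphs of any pattern on the $f\times f$ square. This family can be computed from $\cT$, and it contains $K_{1,5}$.

We begin with (2). Let $a>f+\ell$ be a multiple of $3$ and of the period of a tiling. There is then a pattern $R$ on $\Z_a^2$ in which exactly one $k(u)$ is odd. A connected subgraph with at most $f$ vertices lies within some $f\times f$ square of cells, so $R$ is $\cF$-free. There are $2a^2$ bonds and no loose terminals, so $R$ is not splittable, by Lemma~\ref{lem-parity}. The same lemma shows that $R$ becomes splittable when any one bond is deleted, since this creates loose terminals. Every subgraph on at most $\ell$ vertices misses a cell, and hence a bond, so it is splittable.

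For (1), suppose that some $\cF$-free graph is not splittable, and let $R$ be one with the fewest vertices. Then $R$ is connected and has maximum degree at most $4$. We shall find a periodic tiling.

Fix a vertex $v$ of $R$. The subgraph induced by the ball of radius $\rho$ about $v$ has at most $f$ vertices, so it embeds in a pattern on the $f\times f$ square. We identify the ball with its image. Let $u_0$ be the cell containing $v$, and let $D$ be the set of those cells of the pattern which lie in the $5\times5$ box centred at $u_0$. Restrict the ball to the vertices in cells of $D$, and let $U$ be the vertex set of the component containing $v$. Since $\abs{U}\leq25g$, every edge of $R$ meeting $U$ lies in the ball.

Let $B\subseteq D$ be a set of cells meeting $U$, and let $U_B$ be the set of vertices of $U$ in these cells. Every edge of $R$ leaving $U_B$ is a bond to a cell outside $B$. Call the ends in $U_B$ of these edges the \emph{exits} of $B$, and call $B$ \emph{flexible} if every subset of the exits is the set of exits in some splitting of $R[U_B]$. No such $B$ is flexible. Indeed, $R-U_B$ has a splitting $J$ by minimality. If $B$ were flexible, we could split $R[U_B]$ using exactly those exits whose neighbour outside $U_B$ is not in $J$, and this would give a splitting of $R$.

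By Lemma~\ref{lem-gadget}, a single cell with at most three exits is flexible. So every cell of $D$ which meets $U$ has four exits. Starting from $u_0$, we deduce that the whole $5\times5$ box lies in the pattern, that each of its cells meets $U$, and that all bonds at these cells are edges of $R$.

Next let $u$ be a cell in the $3\times3$ box centred at $u_0$, and suppose that some edge $e$ of $u$ is not in $R[U]$. Let $B$ be the $3\times3$ box centred at $u$, and prescribe any subset of its twelve exits. Given a splitting of $u-e$, prescribe each of the four terminals bonded to $u$ to be chosen exactly when its neighbour in $u$ is not. We have now prescribed all loose terminals of the ring formed by the other eight cells of $B$. By Lemma~\ref{lem-gadget}, we can pick the splitting of $u-e$ so that the congruence of Lemma~\ref{lem-parity} holds for this ring. Hence $B$ is flexible, a contradiction. We have shown that the nine cells in the $3\times3$ box centred at $u_0$, together with the bonds between them, are all contained in $R$.

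Call a subgraph of $R$ a \emph{piece} if it is isomorphic to some $Z_k$, and call two pieces adjacent if they are disjoint and joined by an edge. We have just seen that pieces exist. Let $C$ be any piece, and apply the above with $v\in C$. Both $C$ and all pieces adjacent to it lie in the ball, so they are cells by Lemma~\ref{lem-rigid}. Therefore $C=u_0$, and the pieces adjacent to $C$ are precisely the four neighbouring cells. Their coordinates differ from that of $C$ by $(\pm1,0)$ and $(0,\pm1)$, with each difference occurring once.

Let $\sigma(C)$ and $\tau(C)$ be the adjacent pieces with differences $(1,0)$ and $(0,1)$ respectively. These maps are defined in terms of $R$ alone. They are injective, because the adjacent pieces with differences $(-1,0)$ and $(0,-1)$ are also unique. They commute, because $\sigma\tau(C)$ and $\tau\sigma(C)$ both equal the cell north-east of $u_0$. Moreover, the tile of $C$ matches that of $\sigma(C)$ on the east and that of $\tau(C)$ on the north. Since $\sigma$ and $\tau$ are commuting permutations of a finite set, placing the tile of $\sigma^i\tau^j(C)$ at $(i,j)$ gives a periodic tiling.
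\end{proof}

\section{Proof of the main result}\label{sec-proof}

In view of Lemma~\ref{lem-family}, it remains to express splittability as a Ramsey equivalence.

\begin{theorem}\label{transfer}
Let $\cF$ be a finite family of connected graphs, each with at least one edge, such that $K_{1,5}\in\cF$. One can compute a connected graph $H$ and positive integers $s_F$ such that
\[H\re H+\sum_{F\in\cF}s_FF\]
if and only if every $\cF$-free graph is splittable.
\end{theorem}

Fix $\cF$, let $t=\abs{\cF}$, and let $f\geq6$ be the largest order of a member of $\cF$. Choose an integer $p$ with
\begin{equation}\label{eq-p}
p\geq4^f,\qquad p\geq t(f+4),\qquad 600\,tfp\,(4/5)^p\leq1.
\end{equation}
For an integer $w\geq p$, to be chosen in a moment, put $m=4^pw$ and
\[L=mK_2+wK_{1,2},\qquad H=K_p\vee L,\qquad h=\abs{H},\qquad n=12tfpm.\]
We call the $K_p$ the \emph{spine} of $H$. Note that $2m\leq h\leq3m$, that $H$ has clique number $p+2$ and minimum degree $p+1$, and that $L\subseteq K_{h,h}$.

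\begin{lemma}\label{lem-books}
For all sufficiently large $w$,
\begin{enumerate}
\item $r(K_p,H)\leq ph$, and
\item $K_n$ has a colouring in which every set of $p-2$ vertices has fewer than $w$ common red neighbours and fewer than $m$ common blue neighbours.
\end{enumerate}
\end{lemma}
\begin{proof}
Nikiforov and Rousseau \cite{NiRo} proved that, for fixed $p\geq3$ and large $q$,
\[r(K_p,K_p\vee qK_1)=(p-1)(q+p-1)+1.\]
Take $q=h+r(K_p,K_3)$, so that this is at most $ph$ for large $w$. A colouring of $K_{ph}$ without a red $K_p$ then has a blue $K_p$ with $q$ common blue neighbours. Among these we can embed the components of $L$ in blue, one at a time, since any $r(K_p,K_3)$ vertices contain a blue triangle. This proves (1).

For (2), colour each edge red with probability $1/5$, independently. The numbers of common red and blue neighbours of $p-2$ given vertices are binomial. By \eqref{eq-p}, their means are at most $5^{2-p}n\leq w/2$ and $(4/5)^{p-2}n\leq m/2$ respectively. By Chernoff's inequality, the colouring fails with probability at most $2n^{p-2}e^{-w/6}$, which tends to zero as $w\to\infty$.
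\end{proof}

For each $w$, both conclusions can be checked by a finite search. We take the least $w\geq p$ for which they hold, and define
\[s_F=\left\lceil\frac{(p+3)h}{t\abs{F}}\right\rceil,\qquad H'=H+\sum_{F\in\cF}s_FF,\qquad N=\abs{H'}.\]
Since $tf\leq p\leq h$, we have
\begin{equation}\label{eq-N}
(p+4)h\leq N\leq(p+5)h\qquad\text{and}\qquad 2tfN\leq n.
\end{equation}
Also $s_F\abs{F}\geq(f+4)h$ by \eqref{eq-p}, and so
\begin{equation}\label{eq-drop}
N-s_F\abs{F}\leq(p+1-f)h\qquad\text{for every }F\in\cF.
\end{equation}

Our first step is to describe the colour classes which contain $H$ but not $H'$. Either we can delete a small set and destroy one member of $\cF$, or we can delete a larger set and destroy them all.

\begin{lemma}\label{lem-pack}
If a graph $R$ contains $H$ but not $H'$, then there is a set $X$ of vertices such that either
\begin{enumerate}
\item $\abs{X}\leq(p+1-f)h$ and $R-X$ contains no $K_f$, or
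\item $\abs{X}\leq tfN$ and $R-X$ is $\cF$-free.
\end{enumerate}
In both cases $\abs{X}\leq n/2$ and $R-X$ contains no $K_f$.
\end{lemma}
\begin{proof}
If no member of $\cF$ has $N$ disjoint copies in $R$, take a maximal collection of disjoint copies of each member. The union of their vertex sets satisfies (2).

Suppose instead that $F_0\in\cF$ has $N$ disjoint copies, and let $H''$ be $H'$ without its $s_{F_0}$ copies of $F_0$. A copy of $H''$ in $R$ would miss at least $N-\abs{H''}\geq s_{F_0}$ of the $N$ disjoint copies, and would extend to $H'$. So $R$ contains no $H''$. Start with a copy of $H$, and add the other components of $H''$ one at a time until this becomes impossible. Let $X$ be the set of vertices used. Then $R-X$ omits some member of $\cF$, and hence contains no $K_f$. Together with \eqref{eq-drop}, this gives (1). The final assertion follows from \eqref{eq-N}.
\end{proof}

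Each of these two outcomes has its own recolouring.

\begin{lemma}\label{lem-small}
Let $X$ be a set of at most $(p+1-f)h$ vertices of a graph $G$. If $G-X$ has a colouring with no red $K_f$ and no blue $H$, then $G\nto H$.
\end{lemma}
\begin{proof}
As $(p+1-f)h\leq(p+2-f)(h-1)$, we can divide $X$ into at most $p+2-f$ parts, each with fewer than $h$ vertices. Colour the edges inside the parts blue and all other edges meeting $X$ red. Since $H$ is connected, there is no blue $H$. A red clique has at most $(p+2-f)+(f-1)=p+1$ vertices, so there is no red $H$ either.
\end{proof}

\begin{lemma}\label{lem-large}
Let $X$ be a set of at most $n$ vertices of a graph $G$. Suppose that $G-X$ has a colouring with no blue $H$, in which the red graph is splittable and has maximum degree at most $4$. Then $G\nto H$.
\end{lemma}
\begin{proof}
Let $J$ be a splitting of the red graph on $G-X$, and let $Y$ be the set of vertices outside $X\cup J$. All edges inside $J$ are blue, so $G[J]$ contains no $H$. We colour $G$ as follows.
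\begin{itemize}
\item The edges inside $X$ are coloured as in Lemma~\ref{lem-books}(2).
\item The edges between $X$ and $Y$ are red, and those between $X$ and $J$ are blue.
\item The edges inside $J$ are recoloured red.
\item All other edges keep their colours.
\end{itemize}

Suppose that there is a blue copy of $H$. It must contain some $x\in X$, since $G-X$ has gained no blue edges. Every other vertex of the spine is a blue neighbour of $x$, so the spine lies in $X\cup J$. There are no blue edges inside $J$, so at least $p-1$ vertices of the spine lie in $X$, and therefore the whole copy lies in $X\cup J$. Each of the $m$ components $K_2$ of $L$ then has a vertex in $X$. This gives $p-2$ vertices of $X$ with $m$ common blue neighbours in $X$, a contradiction.

Suppose now that there is a red copy of $H$. In $G-X$ the vertices of $Y$ have red degree at most $4$, which is less than the minimum degree of $H$. A copy avoiding $X$ would therefore lie in $J$, which is impossible. So the copy meets $X$, and its spine lies in $X\cup Y$. The red edges inside $Y$ form a matching. Hence at least $p-2$ vertices of the spine lie in $X$, the whole copy lies in $X\cup Y$, and each of the $w$ components $K_{1,2}$ of $L$ has a vertex in $X$. This gives $p-2$ vertices of $X$ with $w$ common red neighbours in $X$, again a contradiction.
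\end{proof}

For the converse, we turn an arbitrary graph $R$ into a graph $G_R$ in which the use of a splitting cannot be avoided. Let
\[c=2^{\binom{N-1+2\abs{R}}{2}}.\]
We need a graph $\Gamma$ with no $K_{p+1}$, on a linearly ordered vertex set, with the following property. Whenever the edges of $\Gamma$ are coloured with $c$ colours, there are sets $U_1<U_2<\dots<U_p$ of $h$ vertices each, such that all pairs of vertices from different sets are edges of one and the same colour.

By the theorem of Ne\v{s}et\v{r}il and R\"odl \cite{NR}, there is a graph $\Gamma_0$ with no $K_{p+1}$ such that every $c$-colouring of its edges has a monochromatic $K_p$. To obtain $\Gamma$, replace each vertex of $\Gamma_0$ by a sufficiently large independent set, forming an interval in the order, and each edge by a complete bipartite graph. Given a $c$-colouring, apply the bipartite Ramsey theorem once for each edge of $\Gamma_0$. This shrinks the intervals to sets of size $h$ between which each of the bipartite graphs is monochromatic. The property of $\Gamma_0$ then supplies $U_1,\dots,U_p$.

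The vertex set of $G_R$ is $X\cup(V(\Gamma)\times V(R))$, where $X$ is a new set of $N-1$ vertices. We list its edges together with a \emph{standard colouring}.
\begin{itemize}
\item All pairs inside $X$ are red edges.
\item For $u\in V(\Gamma)$ and $ij\in E(R)$, the pair $(u,i)(u,j)$ is a red edge.
\item For $uv\in E(\Gamma)$ and any $i,j\in V(R)$, possibly equal, the pair $(u,i)(v,j)$ is a blue edge.
\item All pairs with exactly one end in $X$ are blue edges.
\end{itemize}

\begin{lemma}\label{lem-notH'}
The standard colouring has no blue $H$. If $R$ is $\cF$-free then $G_R\nto H'$.
\end{lemma}
\begin{proof}
A blue clique has at most one vertex in $X$ and at most $p$ outside it, so there is no blue $H$. The red graph is a disjoint union of $K_{N-1}$ and copies of $R$. Every component of $H'$ contains a member of $\cF$, since $K_{1,5}\subseteq H$. If $R$ is $\cF$-free then a red $H'$ would have to lie inside $X$, which is too small.
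\end{proof}

\begin{lemma}\label{lem-ramsey}
If $R$ is not splittable then $G_R\to H$.
\end{lemma}
\begin{proof}
Suppose that $G_R$ has a colouring with no monochromatic $H$. For each edge $uv$ of $\Gamma$ with $u<v$, the set $X\cup(\{u,v\}\times V(R))$ spans a copy of the fixed graph $K_{N-1}\vee R\vee R$, where we take the copy of $R$ at $u$ first. Assign to $uv$ the colouring of this graph. There are at most $c$ possibilities, so we obtain sets $U_1<\dots<U_p$ as above. Let $U$ be their union. The vertices of $U_2$ occur both as first and as second ends of edges between these sets, and it follows that
\begin{itemize}
\item for $x\in X$ and $u\in U$, the colour of $x(u,i)$ depends only on $x$ and $i$;
\item for $u\in U$ and $ij\in E(R)$, the colour of $(u,i)(u,j)$ depends only on $ij$;
\item for $u\in U_a$ and $v\in U_b$ with $a<b$, the colour of $(u,i)(v,j)$ depends only on the ordered pair $(i,j)$.
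\end{itemize}
In what follows we ignore all edges of $\Gamma$ inside a set $U_a$. Each set $W_i=U\times\{i\}$ then spans a monochromatic complete $p$-partite graph with parts of size $h$. Give the vertex $i$ of $R$ the colour of this graph. We make two observations, both of which also hold with the colours exchanged.

First, if $i$ is blue then all but at most $h-1$ vertices of $X$ are joined to $W_i$ entirely in red. Otherwise, $h$ vertices of $X$ are joined to $W_i$ entirely in blue. They do not span a red $K_h$, so two of them form a blue edge. These two, with one vertex from each of the first $p-2$ parts of $W_i$, form a blue $K_p$. It is joined in blue to the blue $K_{h,h}$ between the last two parts, and so there is a blue $H$.

Secondly, if $i$ and $j$ are blue and adjacent in $R$, then either $W_i\cup W_j$ contains a red $K_{h,h}$, or all the edges $(u,i)(u,j)$ with $u\in U$ are red. Otherwise every edge inside $W_i\cup W_j$ is blue. Taking $(u,i)$ and $(u,j)$ for one $u$ in each of $U_1,\dots,U_{p-2}$ then gives a blue clique on $2(p-2)\geq p$ vertices. It is joined in blue to the blue $K_{h,h}$ between the last two parts of $W_i$, and again there is a blue $H$.

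Suppose now that $R$ contains a path $ijk$ whose three vertices have the same colour, say blue. By the second observation, $W_i\cup W_j\cup W_k$ contains either a red $K_{h,h}$ or $\abs{U}$ disjoint red copies of $K_{1,2}$. In both cases it contains a red $L$. By the first observation and \eqref{eq-N}, at least $ph$ vertices of $X$ are joined in red to all of this $L$. By Lemma~\ref{lem-books}(1) they span a red $K_p$ or a blue $H$, and either gives a monochromatic $H$.

Hence both vertex classes of $R$ induce graphs of maximum degree at most one. Neither class is independent, as it would then be a splitting. So $R$ has an edge with two blue ends and an edge with two red ends. By the second observation, the four corresponding sets $W_i$ contain a red $mK_2$ and a blue $mK_2$. By the first observation and \eqref{eq-N}, there is a set $X'\subseteq X$ of at least $ph$ vertices which is joined in red to the red matching and in blue to the blue matching. It is now enough to find a monochromatic $K_p\vee wK_{1,2}$ in $X'$, since the matching of the same colour completes it to $H$.

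We have $\abs{X'}\geq2pm\geq 4^p\cdot11w$. Repeatedly select a vertex and pass to the larger of its red and blue neighbourhoods. After $2p-1$ steps we obtain a monochromatic $K_p$, say red, which is joined in red to a set $Y\subseteq X'$ of at least $11w$ vertices. If $Y$ contains a red $wK_{1,2}$ then we are done. If not, we can delete at most $3w$ vertices of $Y$ so that the remaining red edges form a matching. Then $Y$ contains a blue clique on $4w\geq p+3w$ vertices, and hence a blue $K_p\vee wK_{1,2}$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
If some $\cF$-free graph $R$ is not splittable, then $G_R\to H$ and $G_R\nto H'$ by Lemmas~\ref{lem-notH'} and~\ref{lem-ramsey}. So $H$ and $H'$ are not equivalent.

Assume now that every $\cF$-free graph is splittable. Since $H\subseteq H'$, we only have to show that $G\nto H'$ implies $G\nto H$. Take a colouring of $G$ with no monochromatic $H'$. We may assume that it has a red $H$.

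Suppose first that it has no blue $H$, and apply Lemma~\ref{lem-pack} to the red graph. In case (1) we have $G\nto H$ by Lemma~\ref{lem-small}. In case (2) the red graph on $G-X$ is $\cF$-free, so it is splittable and has maximum degree at most $4$. Then $G\nto H$ by Lemma~\ref{lem-large}.

Suppose finally that there is also a blue $H$. Applying Lemma~\ref{lem-pack} to both colours gives a set $X$ of at most $n$ vertices such that $G-X$ has no monochromatic $K_f$. As $r(K_f,K_f)\leq4^f\leq p$, the graph $G-X$ contains no $K_p$, and so no $H$. We colour all of $G-X$ blue, and Lemma~\ref{lem-large} again shows that $G\nto H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Given $M$, compute a set of tiles which has a periodic tiling if and only if $M$ halts. Compute $\cF$ by Lemma~\ref{lem-family}, and then $H$ and $H'$ by Theorem~\ref{transfer}. We have $H\re H'$ if and only if every $\cF$-free graph is splittable, and this holds if and only if $M$ does not halt.
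\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A computable bound would allow us to decide equivalence by checking finitely many graphs. For the second assertion, note that every true non-equivalence can be proved in ZFC by exhibiting a finite graph. If ZFC is consistent, it therefore proves no false equivalence. If it proved every true one, we could decide equivalence by searching for a proof or a refutation.
\end{proof}

\section{Ramsey closeness}\label{sec-close}

The graphs $G_R$ can be chosen so that none of their small subgraphs is Ramsey for $H$. This yields arbitrarily large minimal obstructions.

\begin{proof}[Proof of Theorem~\ref{close}]
Suppose that $M$ halts, and fix $\ell$. Let $R$ be the graph given by Lemma~\ref{lem-family}(2). By Lemmas~\ref{lem-notH'} and~\ref{lem-ramsey}, the graph $G_R$ has a subgraph $G$ which is Ramsey-minimal for $H$ and is not Ramsey for $H'$. Thus $G\in\cD(H,H')$.

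Suppose that $\abs{G}\leq\ell$, and give $G-X$ the standard colouring. It has no blue $H$. Its red graph is a disjoint union of subgraphs of $R$ on at most $\ell$ vertices, so it is splittable and has maximum degree at most $4$. As $\abs{X}<N\leq n$, Lemma~\ref{lem-large} gives $G\nto H$, a contradiction. Hence $\abs{G}>\ell$. Since $\ell$ was arbitrary, $\cD(H,H')$ is infinite.

If $M$ does not halt then $\cD(H,H')$ is empty. So $H$ and $H'$ are Ramsey close if and only if $M$ does not halt.
\end{proof}

\section{Further remarks}

Theorem~\ref{main} shows in particular that one cannot decide whether every Ramsey graph for $H$ is also Ramsey for $H'$. By contrast, Barsukov, Pinsker, and Rydval \cite{BPR} proved that containment is decidable for edge-colouring problems in which the forbidden patterns are excluded up to homomorphism. Our argument depends on counting disjoint copies, which homomorphisms cannot do. For the same reason $H'$ is disconnected, and the argument does not address the question from \cite{FGLPS} of whether two non-isomorphic connected graphs can be equivalent.

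The graph $H$ is a clique joined to a forest. It is natural to ask whether the forest can be dispensed with.

\begin{quest}
Is there an algorithm which, given $n$ and a graph $F$, decides whether $K_n\re K_n+F$?
\end{quest}

Our proof uses the fact that the bounds $(p+1-f)h$ in Lemma~\ref{lem-small} and $ph$ in Lemma~\ref{lem-books} have ratio close to one, while the bound $n$ in Lemma~\ref{lem-large} is far larger than both. For cliques, the same approach would need comparisons between neighbouring Ramsey numbers which we are unable to prove.

We have only considered two colours. If $M$ does not halt then our graphs are equivalent for every number of colours, because a two-colour equivalence between a graph and one of its subgraphs always persists \cite{ARU}. If $M$ halts, however, they may still become equivalent when more colours are allowed.

\begin{quest}
Is Ramsey equivalence for $q$ colours undecidable for every fixed $q\geq3$? Can one decide whether two graphs are equivalent for all sufficiently large $q$?
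\end{quest}

\end{document}
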